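\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\C}{{\bf C}}
\newcommand{\Met}{{{\cal M}et}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cS}{{\cal S}}
\newcommand{\oR}{{\overline{\cal R}}}
\newcommand{\oBG}{{\overline{BG}}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\proof}{{\it Proof.$\:\:\:\:$}}
\newcommand{\hB}{\hspace*{\fill}$\Box$\par\bigskip}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ddd}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{fact}[prop]{Fact}

\title{Borel classes and cohomology of volume preserving diffeomorphism groups}
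\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a manifold of dimension $n\ge 3$ with a volume form. Averaging
Borel's forms $\tr(g^{-1}dg)^{4k+1}$ and their products over $M$ gives closed
invariant forms on the space of Riemannian metrics, and hence cohomology classes
of the group of volume preserving diffeomorphisms. These classes go back to
Hurder and Reznikov. We study whether they survive on the identity component.
If $M$ is closed and its rational Pontrjagin classes vanish, for example if $M$
is a sphere or a $3$-manifold, then we show that all of them do, in the
cohomology of the abstract group as well as of its Lie algebra. For arbitrary
$M$ we show that the classes of degree at most $n+1$ are algebraically
independent and take all real values. As a consequence, for every closed $M$
the identity component has a bounded class of degree $5$ which is non-zero in
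ordinary cohomology.
\end{abstract}

\tableofcontents

\section{The forms $T_a$}\label{forms}

Throughout, $M$ is a connected manifold of dimension $n\ge 3$ without boundary,
and $\omega$ is a volume form on $M$. We write $G=G(M)$ for the group of
diffeomorphisms which can be joined to the identity by a compactly supported
isotopy preserving $\omega$. Its Lie algebra $\g$ consists of the compactly
supported divergence free vector fields. We fix a Riemannian metric $g_b$ and let
$\Met(M)$ be the convex set of metrics which agree with $g_b$ outside of a
compact set. An element $f\in G$ acts on it by $g\mapsto f_*g$.
Cohomology has real coefficients unless we indicate others. For a group,
$H^*$ is the cohomology of the abstract group, and $H^*_c$ is continuous
cohomology.

In \cite{bunke} Bunke obtains cohomology classes of a diffeomorphism group by
integrating a closed invariant form on $\Met(M)$ over affine simplices. His form
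is the higher analytic torsion form. We apply this construction to forms which
are made from $\omega$.

Let $\cC$ be the cone of positive definite symmetric $n\times n$-matrices, and
let $\cP=SL(n,\R)/SO(n)\subset\cC$ be the set of those of determinant one. We put
$m:=[\frac{n-1}{2}]$ and
$$b_k:=\tr\,(g^{-1}dg)^{4k+1}\in\Omega^{4k+1}(\cC),\quad 1\le k\le m\ .$$
These forms are closed and $GL(n,\R)$-invariant, and they are pulled back from
$\cP$ by the radial projection. Let $\cB=\oplus_p\cB^p$ be the algebra which they
generate. By invariance, $a\in\cB^p$ defines a form on the cone of scalar
products of every $n$-dimensional real vector space. For scalar products
$g_0,\dots,g_p$ we set
$$\bar a(g_0,\dots,g_p):=\int_{[g_0,\dots,g_p]}a\ ,$$
where $[g_0,\dots,g_p]$ is the affine simplex with these vertices. The function
$\bar a$ is smooth, alternating and invariant. Stokes' theorem gives
\begin{equation}\label{coc}
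\sum_{i=0}^{p+1}(-1)^i\,\bar a(g_0,\dots,\hat g_i,\dots,g_{p+1})=0\ .
\end{equation}
Hence the restriction of $\bar a$ to $\cP^{p+1}$ represents a class
$[a]\in H^p_c(SL(n,\R))$. The van Est isomorphism
$H^*_c(SL(n,\R))\cong H^*(SU(n)/SO(n))$ gives the following classical
description (see \cite{borelwallach}, \cite{mimuratoda}).

\begin{fact}\label{vanest}
$\cB$ is the exterior algebra on $b_1,\dots,b_m$, and $a\mapsto[a]$ embeds it as a
subalgebra of $H^*_c(SL(n,\R))$. If $n$ is odd, then this subalgebra is
everything. If $n$ is even, then $H^*_c(SL(n,\R))=\cB\otimes\R[e]/(e^2)$, where
$e\in H^n_c(SL(n,\R))$ is the Euler class of flat bundles.
\end{fact}

For $p>0$ and $a\in\cB^p$ we define a $p$-form $T_a$ on $\Met(M)$ by
$$T_a(g)(h_1,\dots,h_p):=\int_M a(g(x))\big(h_1(x),\dots,h_p(x)\big)\,\omega(x)\ ,$$
where the $h_i$ are compactly supported sections of $S^2T^*M$.

\begin{lem}
$T_a$ is closed and $G$-invariant.
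\end{lem}
\proof
We have $T_a=\int_M(\ev_x^*a)\,\omega(x)$, where $\ev_x(g):=g(x)$. Each
$\ev_x^*a$ is closed, and we may differentiate under the integral. For $f\in G$
the differential of $f$ identifies the cones over $x$ and $f(x)$ and preserves $a$.
Invariance now follows from $f^*\omega=\omega$ by a change of variables.
\hB

\section{Group cohomology classes of $G$}\label{group}

Following \cite{bunke}, Sec.~2, we integrate $T_a$ over the affine simplex with
vertices $f_{0*}g_b,\dots,f_{p*}g_b$, where $f_i\in G$. By Fubini's theorem the
result is
\begin{equation}\label{ca}
c_a(f_0,\dots,f_p)=\int_M\bar a\big((f_{0*}g_b)(x),\dots,(f_{p*}g_b)(x)\big)\,\omega(x)\ .
\end{equation}
This is a smooth $G$-invariant cochain, and it is a cocycle by (\ref{coc}).

\begin{lem}\label{prism}
The cohomology class of $c_a$ is independent of $g_b$.
\end{lem}
\proof
Let $g_b'$ be any other metric, and put $g_i:=(f_{i*}g_b)(x)$,
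$g_i':=(f_{i*}g_b')(x)$. By (\ref{coc}) the difference
$\bar a(g_0',\dots,g_p')-\bar a(g_0,\dots,g_p)$ is the coboundary of
\begin{equation}\label{pr}
\sum_{i=0}^{p-1}(-1)^i\,\bar a(g_0,\dots,g_i,g_i',\dots,g_{p-1}')\ .
\end{equation}
Outside of the supports of the $f_i$ the arguments take at most two different
values. Since $\bar a$ is alternating and $p\ge5$, the expression (\ref{pr})
vanishes there. So we can integrate it against $\omega$.
\hB

\begin{ddd}
For $a\in\cB^p$, $p>0$, we let $\cR(a)\in H^p(G)$ be the class of $c_a$.
\end{ddd}

The map $\cR$ is linear, but in general it is not multiplicative. Formula
(\ref{ca}) also makes sense on the other components of the volume preserving
group. The classes $\cR(b_k)$ are the Borel classes of Reznikov \cite{reznikov},
and they are fibre integrals of the $\mu$-classes of Hurder \cite{hurder}. Our
problem is to decide whether they vanish on $G$.

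Bunke evaluates his class on the subgroup $SL(2,\R)$ acting on the circle.
Similarly, for $M=T^n$ the cocycle $c_a$ restricts to $\vol(M)\,\bar a$ on
$SL(n,\Z)$. But this subgroup meets $G$ only in the identity. It also loses
classes: for odd $n$ the class $[b_m]$ vanishes on $SL(n,\Z)$ by
\cite{bismutlott}. In Sections \ref{affine} and \ref{closed} we use the group
$SL(n,\Q)\ltimes\Q^n$ instead. We do not make it act on $M$. Its homology reaches
$G$ through the classifying space for foliations.

\section{Lie algebra cohomology classes of $\g$}\label{lie}

Let $o:G\to\Met(M)$ be the orbit map $o(f):=f_*g_b$. The form $o^*T_a$ is closed
and left invariant. Its value at the identity is therefore a continuous Lie
algebra cocycle
$$\tau_a(X_1,\dots,X_p):=T_a(g_b)(-L_{X_1}g_b,\dots,-L_{X_p}g_b),\quad X_i\in\g\ .$$
Up to a constant factor it is the derivative of $c_a$ (\cite{bunke}, Sec.~3).

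We shall test $c_a$ and $\tau_a$ on one and the same space. Let $\oBG$ be the
realization of the simplicial set of smooth singular simplices of $G$ (compactly
supported families) modulo left translation. It is the homotopy fibre of
$BG^\delta\to BG$, where $G^\delta$ is $G$ with the discrete topology. The map
$\oBG\to BG^\delta$ assigns to a simplex the sequence of its vertices. Let
$\oR(a)\in H^p(\oBG)$ be the pull-back of $\cR(a)$.

A left invariant form on $G$ is a simplicial differential form on $\oBG$. By the
simplicial de Rham theorem, integration gives a homomorphism of algebras
$I:H^*(\g)\to H^*(\oBG)$, where $H^*(\g)$ is the continuous Lie algebra
cohomology.

\begin{lem}\label{both}
We have $I[\tau_a]=\oR(a)$.
\end{lem}
\proof
Let $\sigma$ be a smooth $p$-simplex of $G$. The first class is represented by the
integral of $T_a$ over $o\circ\sigma$. The second is represented by its integral
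over the affine simplex with the same vertices. The straight line homotopy between
these two simplices is $G$-equivariant and compatible with faces. Integration of
$T_a$ over these homotopies for $(p-1)$-simplices gives a cochain on $\oBG$. By
Stokes' theorem its coboundary is the difference of the two cocycles.
\hB

Thus, if a polynomial in the classes $\oR(a)$ is non-zero, then the corresponding
polynomial is non-zero in $H^*(G)$, in $H^*_c(G)$, and in $H^*(\g)$.

\section{Classes of Haefliger structures}\label{haef}

Let $\cG$ be an \'etale groupoid whose object manifold $\cG_0$ has dimension $n$
and carries an invariant volume form $\omega$. Let $\cG_p$ be the manifold of
strings $x_0\leftarrow x_1\leftarrow\dots\leftarrow x_p$ of arrows. By integration,
a cocycle of the double complex $\Omega^q(\cG_p)$ defines a cohomology class of the
classifying space $B\cG$ \cite{bss}.

We choose a Riemannian metric on $\cG_0$. Given a string, we transport the scalar
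products at the points $x_i$ to $x_0$ and call the results $g_0,\dots,g_p$. For
$a\in\cB^p$ we consider
$$\bar a(g_0,\dots,g_p)\,\omega\in\Omega^n(\cG_p)\ .$$
This form is closed, because $\dim\cG_p=n$. Its simplicial coboundary vanishes by
(\ref{coc}) and the invariance of $\omega$. We obtain a class
$$\mu_a\in H^{n+p}(B\cG)\ .$$
By (\ref{pr}) it does not depend on the metric. Hence it is natural for \'etale
functors which preserve the volume forms. We write $u:=\mu_1\in H^n(B\cG)$ for the
class of $\omega$ itself.

Let $\Gamma$ be the groupoid of germs of diffeomorphisms of $\R^n$ which preserve
the standard volume form. An atlas of volume preserving charts of $\cG_0$ gives a
groupoid which is equivalent to $\cG$ and maps to $\Gamma$. The resulting
classifying map $B\cG\to B\Gamma$ pulls $\mu_a$ back to $\mu_a$. The classes
$\mu_a\in H^*(B\Gamma)$ are among the $\mu$-classes of \cite{hurder}.

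The derivative induces a map $\nu:B\Gamma\to BSL(n,\R)\simeq BSO(n)$. We replace
spaces by weakly equivalent CW complexes and maps by fibrations whenever necessary.
Let $X$ be the fibre of $\nu$. If $M$ is closed, then we let $\cS(M)$ be the space
of lifts along $\nu$ of the classifying map $M\to BSO(n)$ of $TM$. The form $\omega$
defines one such lift, and we denote its component by $\cS_0(M)$. For $\R^n$ with
the standard volume form we let $\cS_0(\R^n):=\Omega^n_0X$ be the component of the
constant loop.

The pull-back of the flat $M$-bundle $B(G^\delta\ltimes M)\to BG^\delta$ to $\oBG$
is canonically trivial as a smooth bundle. The adjoint of its classifying map
$\oBG\times M\to B\Gamma$ is a map
$$\theta:\oBG\to\cS_0(M)\ .$$
We need the following results, for which we recall that $n\ge3$.

\begin{fact}\label{mcduff}
\begin{enumerate}
\item $X$ is $(n-1)$-connected, evaluation of $u$ is an isomorphism
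$\pi_n(X)\to\R$, and $\pi_{n+1}(X)=0$.
\item If $M$ is closed or $M=\R^n$, then $\theta$ induces an isomorphism in
integral homology.
\end{enumerate}
\end{fact}
Assertion 2 is McDuff's volume preserving version of the Mather--Thurston theorem
\cite{mcduff}. For assertion 1 see \cite{haefliger} and \cite{mcduff}. The
vanishing of $\pi_{n+1}(X)$ rests on Thurston's perfectness theorem
(\cite{banyaga}, Ch.~5). In particular, $B\Gamma$ is simply connected.

For closed $M$ we let $\kappa_a\in H^p(\cS_0(M))$ be the integral over $M$ of the
pull-back of $\mu_a$ by the evaluation $\cS_0(M)\times M\to B\Gamma$. For $M=\R^n$
we use the evaluation $\Omega_0^nX\times S^n\to X\to B\Gamma$ and integrate over
$S^n$. From now on $\pm$ denotes a sign which depends only on $n$ and $p$.

\begin{lem}\label{fibre}
If $M$ is closed or $M=\R^n$, and $a\in\cB^p$, $p>0$, then
$\theta^*\kappa_a=\pm\oR(a)$.
\end{lem}
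\proof
Let $M$ be closed. The double complex of $G^\delta\ltimes M$ is the complex of group
cochains with values in $\Omega^*(M)$. Fibre integration is induced by
$\int_M:\Omega^n(M)\to\R$. By (\ref{ca}) it maps our representative of $\mu_a$ to
$\pm c_a$. We pull this identity back to $\oBG$.

Let $M=\R^n$, let $g_b$ be the Euclidean metric, and let $D_r$ be the open ball of
radius $r$. Taking germs is a functor $G(D_r)^\delta\ltimes\R^n\to\Gamma$ which
maps all arrows over $\R^n\setminus D_r$ to units. Our representative of $\mu_a$
vanishes on strings of units. So it defines a class relative to the contractible
subspace $\Gamma_0=\R^n$ of $B\Gamma$. The argument above now applies with fibre
integration for the pair $(\R^n,\R^n\setminus D_r)$. It proves the identity on
$\overline{BG(D_r)}$. Every homology class of $\oBG$ comes from one of these
subspaces.
\hB

\section{Computations for the affine group}\label{affine}

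Let $L:=SL(n,\Q)$ and $A:=L\ltimes\Q^n$, both with the discrete topology. The group
$A$ acts on $\R^n$ by volume preserving affine maps. Since $\R^n$ is contractible,
the classifying space of the groupoid $A\ltimes\R^n$ is a model for $BA$. We obtain
a map $\gamma:BA\to B\Gamma$ and classes $u,\mu_a\in H^*(A)$. We consider
$H^*(L)$ as a subalgebra of $H^*(A)$.

\begin{lem}\label{prod}
In $H^*(A)$ we have $\mu_a=\pm[a]\cup u$.
\end{lem}
\proof
We use the Euclidean metric. Then $\bar a(g_0,\dots,g_p)$ depends only on the linear
parts of the group elements in a string. So it is locally constant, and it is the
group cocycle which represents $[a]$. Our representative of $\mu_a$ is the product
of this cocycle with the cocycle $\omega$.
\hB

The arithmetic input is the following consequence of the computation of the
cohomology of $S$-arithmetic groups by Blasius, Franke and Grunewald
(\cite{bfg}, Thm.~1).

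\begin{fact}\label{bfg}
Let $E$ be a finite-dimensional algebraic representation of $SL(n,\R)$, and let
$q\ge0$. If $N$ has sufficiently many prime factors, then the restriction
$H^q_c(SL(n,\R),E)\to H^q(SL(n,\Z[1/N]),E)$ is an isomorphism.
\end{fact}

Homology commutes with increasing unions, and cohomology with coefficients in $E$
is dual to homology with coefficients in $E^*$. It follows that
\begin{equation}\label{by}
H^*_c(SL(n,\R),E)\cong H^*(L,E)\ .
\end{equation}
For trivial $E$ this is the theorem of Borel and Yang \cite{borelyang}. If $E$ is
irreducible and non-trivial, then the left-hand side vanishes by Wigner's lemma
(\cite{borelwallach}, I.4.1).

\begin{lem}\label{ring}
The class $u$ is rational, $u^2=0$, and $H^*(A,\Q)$ is a free $H^*(L,\Q)$-module
with basis $1,u$.
\end{lem}
\proof
We have $H^j(\Q^n)=\Lambda^j(\R^n)^*$. This representation is irreducible and
non-trivial for $0<j<n$. By (\ref{by}) the Hochschild--Serre spectral sequence
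$$E_2^{i,j}=H^i(L,\Lambda^j(\R^n)^*)\Longrightarrow H^{i+j}(A)$$
has only the rows $j=0$ and $j=n$, and both are equal to $H^*(L)$. In particular,
$H^*(A)$ is finite-dimensional, so that $H^*(A)=H^*(A,\Q)\otimes\R$.

Conjugation by the dilation $x\mapsto2x$ is an automorphism $\Delta$ of $A$. It acts
on the row $j$ by the factor $2^j$. Hence the spectral sequence degenerates, and the
two rows give the eigenspaces of $\Delta^*$ on $H^*(A)$ for the eigenvalues $1$ and
$2^n$. The dilation multiplies $\omega$ by $2^n$, so $\Delta^*u=2^nu$. The
eigenspace for $2^n$ in $H^n(A)$ is one-dimensional and defined over $\Q$. The class
$u$ has the value $1$ on the fundamental class of $\Z^n\subset A$, because
$\R^n/\Z^n$ has volume $1$. Therefore $u$ is rational and generates $E_2^{0,n}$.
This gives the module structure. Finally, $u^2=0$ because $4^n$ is not an eigenvalue
of $\Delta^*$.
\hB

For a simply connected space $Y$ we denote its rationalization by $Y_\Q$, and we
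identify the real cohomology of the two spaces. We put
$$Z:=S^5\times S^9\times\dots\times S^{4m+1}\ .$$
Let $s\in H^n(Z\times S^n,\Z)$ be the pull-back of the orientation class of $S^n$.
By $p_i$ and (for even $n$) $e$ we also denote the rational Pontrjagin classes and
the Euler class of $\nu$.

\begin{prop}\label{model}
Let $\chi\in\Z$, with $\chi=0$ if $n$ is odd. There exist a map
$F:Z\times S^n\to B\Gamma_\Q$ and an isomorphism of algebras $j:\cB\to H^*(Z)$ such
that
\begin{enumerate}
\item $F^*p_i=0$ for all $i>0$, and $F^*e=\chi s$ if $n$ is even,
\item $F^*u=s$,
\item $F^*\mu_a=\pm j(a)\cup s$ for all homogeneous $a\in\cB$.
\end{enumerate}
\end{prop}
\proof
We give the proof for even $n$. For odd $n$ one omits $e$ and the last factor of the
space $W$ below.

By (\ref{by}) and Fact \ref{vanest} we can choose indecomposable classes
$x_k\in H^{4k+1}(L,\Q)$, $1\le k\le m$. Together with $e$ they generate $H^*(L,\Q)$.
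Counting dimensions and using Lemma \ref{ring} we get
$$H^*(A,\Q)=\Lambda(x_1,\dots,x_m)\otimes\Q[u]/(u^2)\otimes\Q[e]/(e^2)\ .$$
The space $S^n_\Q$ is $K(\Q,n)$ for odd $n$, and it is the homotopy fibre of the cup
square $K(\Q,n)\to K(\Q,2n)$ for even $n$. So every rational class of degree $n$
with square zero is induced by a map to $S^n_\Q$. The classes $x_k$, $u$, $e$
therefore define a map
$$w:BA\to W:=\prod_{k=1}^mK(\Q,4k+1)\times S^n_\Q\times S^n_\Q\ .$$
It induces an isomorphism in rational cohomology, and hence in rational homology.

We consider $w$ as an inclusion. The space $B\Gamma_\Q$ is simply connected, and its
homotopy groups are $\Q$-vector spaces. So all obstruction groups
$H^{i+1}(W,BA;\pi_i(B\Gamma_\Q))$ vanish, and $\gamma$ extends to a map
$\psi:W\to B\Gamma_\Q$.

Let $\phi:Z\times S^n\to W$ be the map with the following components. To
$K(\Q,4k+1)$ it is the orientation class of $S^{4k+1}$. To the two copies of
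$S^n_\Q$ it is the projection to $S^n$, followed by a map of degree $1$ and of
degree $\chi$, respectively. We put $F:=\psi\circ\phi$. Then
$F^*=\Phi\circ\gamma^*$, where $\Phi:=\phi^*\circ(w^*)^{-1}$ satisfies $\Phi(u)=s$
and $\Phi(e)=\chi s$.

The bundle $\gamma^*\nu$ is the flat bundle defined by the linear part $A\to L$.
Its rational Pontrjagin classes vanish by Chern--Weil theory, and its Euler class is
$e$. This proves 1 and 2.

Let $j(a)$ be the restriction of $\Phi[a]$ to $Z\times\{*\}$. The homomorphism
$H^*(L)\to H^*(Z)$ induced by $\Phi$ is surjective, and its kernel is the ideal
generated by $e$. By Fact \ref{vanest} the subalgebra $\cB$ is a complement of this
ideal. So $j$ is an isomorphism. The difference $\Phi[a]-j(a)$ is a multiple of $s$,
and $s^2=0$. Assertion 3 now follows from Lemma \ref{prod}.
\hB

\section{Computations for closed manifolds}\label{closed}

In this section $M$ is closed, and $p_i(TM)=0$ in $H^{4i}(M,\Q)$ for all $i>0$.
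Multiplying $\omega$ by a positive constant does not change $G$, and it multiplies
all $\cR(a)$ by this constant. So we may assume that $\int_M\omega=1$.

Since $B\Gamma$, $BSO(n)$ and $X$ are simply connected, the fibre of
$\nu_\Q:B\Gamma_\Q\to BSO(n)_\Q$ is $X_\Q$. Let $t:M\to BSO(n)_\Q$ be the map given
by $TM$, and let $\cS'$ be the space of its lifts along $\nu_\Q$. Let $\cS_0'$ be
the component which receives $\cS_0(M)$. The classes $\kappa_a$ are defined on
$\cS'_0$ by the same formula as before, and they pull back to the classes $\kappa_a$
on $\cS_0(M)$.

\begin{lem}\label{sect}
\begin{enumerate}
\item The map $\cS_0(M)\to\cS_0'$ induces an isomorphism in real cohomology.
\item A lift $\sigma\in\cS'$ belongs to $\cS_0'$ if and only if $\int_M\sigma^*u=1$.
\end{enumerate}
\end{lem}
\proof
$\cS(M)$ is the space of sections of a fibration over the finite complex $M$ with
simply connected fibre $X$, and $\cS'$ is the space of sections of its fibrewise
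rationalization. In this situation the components of both spaces are nilpotent, and
the induced map between corresponding components is a rationalization
\cite{moller}. This proves 1.

The fibre $X_\Q$ is $(n-1)$-connected, and $\pi_n(X_\Q)=\R$. Since $\dim M=n$, the
only obstruction to a vertical homotopy between two lifts $\sigma,\sigma'$ is their
difference class in $H^n(M,\pi_n(X_\Q))$. The coefficients are untwisted, because
$BSO(n)_\Q$ is simply connected. The class $u$ is defined on the total space and
induces the isomorphism $\pi_n(X_\Q)\cong\R$. Hence the difference class is
$\pm(\sigma^*u-\sigma'^*u)$. The lift defined by $\omega$ pulls $u$ back to
$[\omega]$. This proves 2.
\hB

Let $F$ be the map of Proposition \ref{model} for the Euler characteristic
$\chi=\chi(M)$, and let $q:M\to S^n$ be a map of degree one. We put
$$F_M:=F\circ({\rm id}\times q):Z\times M\to B\Gamma_\Q\ .$$
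The space $BSO(n)_\Q$ is a product of Eilenberg--MacLane spaces, with one factor for
each of $p_1,\dots,p_m$ and, if $n$ is even, one for $e$. By Proposition
\ref{model}, 1, and our assumption on $M$, the maps $\nu_\Q\circ F_M$ and
$t\circ{\rm pr}_M$ have the same effect on these classes. So they are homotopic.
Lifting a homotopy we can arrange that they are equal. Then $F_M$ is adjoint to a
map $f:Z\to\cS'$.

By Proposition \ref{model}, 2, and Lemma \ref{sect}, 2, the image of $f$ lies in
$\cS_0'$. By Proposition \ref{model}, 3, we have $f^*\kappa_a=\pm j(a)$. In the diagram
$$H^*(\oBG)\stackrel{\theta^*}{\longleftarrow}H^*(\cS_0(M))\longleftarrow
H^*(\cS_0')\stackrel{f^*}{\longrightarrow}H^*(Z)$$
the first two arrows are isomorphisms by Fact \ref{mcduff} and Lemma \ref{sect}.
By Lemma \ref{fibre} the resulting homomorphism of algebras $H^*(\oBG)\to H^*(Z)$
maps $\oR(a)$ to $\pm j(a)$. Since $j$ is an isomorphism of algebras, this and Lemma
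\ref{both} prove our main result.

\begin{theorem}\label{main}
Let $M$ be a closed connected manifold of dimension $n\ge3$ with a volume form, and
assume that its rational Pontrjagin classes vanish. Then the linear maps
$$\cB^{>0}\to H^*(G),\quad a\mapsto\cR(a),\qquad
\cB^{>0}\to H^*(\g),\quad a\mapsto[\tau_a]$$
are injective, and so is $a\mapsto\oR(a)$. In each of the three cases the product of
the images of $b_1,\dots,b_m$ is non-zero. In particular,
$\cR(b_k)\in H^{4k+1}(G)$ is non-zero whenever $n\ge2k+1$.
\end{theorem}

The bound $n\ge2k+1$ is optimal, since $\tr(g^{-1}dg)^{4k+1}=0$ for $n\le2k$. The
theorem applies to spheres, tori, compact Lie groups, closed oriented hyperbolic
manifolds, and all closed oriented $3$-manifolds.

\section{Computations for Euclidean space}\label{local}

In degrees at most $n+1$ we can drop all assumptions on $M$. We put
$V:=\oplus_{0<p\le n+1}\cB^p$ and let $S(V)$ be the free graded commutative algebra
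on the graded vector space $V$. We begin with $M=\R^n$.

\begin{lem}\label{lin}
The linear map $V\to H^*(\Omega^n_0X)$, $a\mapsto\kappa_a$, is injective.
\end{lem}
\proof
Let $F$ be the map of Proposition \ref{model} for $\chi=0$. Then $\nu_\Q\circ F$ is
null-homotopic, so $F$ lifts to $\tilde F:Z\times S^n\to X_\Q$. Let $Z'$ be the
$(n+1)$-skeleton of $Z$ for the product cell structure. The cellular differential of
$Z$ vanishes. Hence the restriction $H^p(Z)\to H^p(Z')$ is an isomorphism for
$p\le n+1$.

By Fact \ref{mcduff}, 1, the map $u:X_\Q\to K(\R,n)$ is $(n+2)$-connected. So a map
$Z'\to X_\Q$ is null-homotopic if it pulls $u$ back to zero. Since $\tilde F^*u=s$,
this applies to the restriction of $\tilde F$ to $Z'\times\{*\}$. After a homotopy,
the restriction of $\tilde F$ to $Z'\times S^n$ is therefore adjoint to a map
$Z'\to\Omega^nX_\Q$. Its image lies in one component. We add a fixed loop in order to
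get a map $f:Z'\to\Omega_0^nX_\Q$.

The classes $\kappa_a$ are primitive with respect to loop addition, since an integral
over $S^n\vee S^n$ is the sum of the integrals over the two spheres. In particular,
adding a fixed loop does not change their pull-backs in positive degree. We get
$f^*\kappa_a=\pm j(a)_{|Z'}$, and this is non-zero for $0\not=a\in V$. Finally,
$\Omega^n_0X\to\Omega^n_0X_\Q$ induces an isomorphism in real cohomology.
\hB

\begin{theorem}\label{loc}
Let $M$ be any connected manifold of dimension $n\ge3$ with a volume form.
\begin{enumerate}
\item The homomorphisms of algebras $S(V)\to H^*(G)$ and $S(V)\to H^*(\g)$ which
extend $a\mapsto\cR(a)$ and $a\mapsto[\tau_a]$ are injective.
\item For $0<p\le n+1$ the homomorphism $H_p(G,\Z)\to\Hom(\cB^p,\R)$ given by
evaluation of the classes $\cR(a)$ is surjective.
\end{enumerate}
\end{theorem}
\proof
By Lemma \ref{both} it suffices to prove both assertions for $\oBG$ and the classes
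$\oR(a)$.

Let $M=\R^n$. The primitive classes $\kappa_a$, $a\in V$, generate a connected Hopf
algebra $H\subset H^*(\Omega^n_0X)$, and $S(V)\to H$ is a homomorphism of Hopf
algebras. In characteristic zero the space of primitive elements of $S(V)$ is $V$.
A non-zero element of lowest degree in the kernel would be primitive, contrary to
Lemma \ref{lin}. Assertion 1 now follows from Fact \ref{mcduff}, 2, and Lemma
\ref{fibre}.

We take $g_b$ to be Euclidean. Conjugation by the dilation $x\mapsto\lambda x$,
$\lambda>0$, is an automorphism $\Delta_\lambda$ of $G$. It does not change the
Jacobian matrices at corresponding points. So (\ref{ca}) gives
\begin{equation}\label{scale}
\Delta_\lambda^*\,\oR(a)=\lambda^n\,\oR(a)\ .
\end{equation}
The image of $H_p(\oBG,\Z)\to\Hom(\cB^p,\R)$ is a subgroup which spans the target
by 1. By (\ref{scale}) it is stable under positive scalars. Hence it is everything.

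For general $M$ we choose a volume preserving embedding of a closed ball
$\bar D_r\subset\R^n$ into $M$, and a metric $g_b$ which is Euclidean on it. Then
$G(D_r)$ is a subgroup of $G(M)$ and of $G(\R^n)$, and the two restrictions of $c_a$
agree. If $z$ is a homology class of $\overline{BG(\R^n)}$, then
$\Delta_{\lambda*}z$ comes from $\overline{BG(D_r)}$ for all small $\lambda$.

Given $0\not=P\in S(V)$ we choose $z$ such that the class defined by $P$ does not
vanish on $z$. By (\ref{scale}) its value on $\Delta_{\lambda*}z$ is a polynomial in
$\lambda$ which is non-zero at $\lambda=1$. So it is non-zero for some arbitrarily
small $\lambda$. This proves 1. If an integral class $z$ realizes
$\ell\in\Hom(\cB^p,\R)$, then so does $N\Delta_{\lambda*}z$ with $\lambda^n=1/N$.
For a large integer $N$ this class comes from $\overline{BG(D_r)}$. This proves 2.
\hB

\section{Bounded classes}\label{bounded}

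We call a cohomology class bounded if it has a bounded representative. For classes
of $SL(n,\R)$ we require this representative to be continuous.

\begin{lem}\label{bd}
Assume that $\vol(M)<\infty$. If $a\in\cB^p$, $p>0$, and $[a]$ is bounded, then
$\cR(a)$ has a representative of supremum norm at most $C\vol(M)$, where $C$ depends
only on $a$.
\end{lem}
\proof
Averaging over $SO(n)$ and alternating we find $SL(n,\R)$-invariant continuous
alternating functions $\beta$ on $\cP^{p+1}$ and $\eta$ on $\cP^p$ such that $\beta$
is bounded and $\bar a=\beta+\delta\eta$. We choose $g_b$ with Riemannian volume form
$\omega$. Then $(f_*g_b)(x)$ has determinant one in every basis of $T_xM$ of
$\omega$-volume one. So we can insert $\beta$ and $\eta$ into (\ref{ca}) in place of
$\bar a$. The integrands are continuous, and they have compact support because
$\beta$ and $\eta$ are alternating. We obtain $c_a=c_\beta+\delta c_\eta$ with
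$\|c_\beta\|_\infty\le\|\beta\|_\infty\vol(M)$.
\hB

The class $[b_1]$ is bounded for all $n\ge3$. Indeed, up to a non-zero factor it is
the restriction of the Borel class in $H^5_c(GL(n,\C))$. Goncharov \cite{goncharov}
represents the latter by a measurable cocycle which is a fixed finite linear
combination of values of the single-valued trilogarithm. This function is bounded,
and convolution turns a bounded measurable cocycle into a bounded continuous one.
For $n=3$ see also \cite{bucher}.

We now apply Theorem \ref{main} if $n=3$, and Theorem \ref{loc} if $n\ge4$. Together
with Lemma \ref{bd} they give the following.

\begin{theorem}\label{bdthm}
Let $M$ be closed of dimension $n\ge3$, or of finite volume and dimension $n\ge4$.
Then $\cR(b_1)$ is bounded and non-zero. Hence the comparison map
$H^5_b(G)\to H^5(G)$ from bounded to ordinary cohomology is non-zero.
\end{theorem}

Thus, for a closed oriented $5$-manifold $N$ with simplicial volume $\|N\|$ and a
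homomorphism $\rho:\pi_1(N)\to G$, there is an inequality of Milnor--Wood type
$$|\langle\rho^*\cR(b_1),[N]\rangle|\le C_n\,\vol(M)\,\|N\|\ .$$
Its left-hand side is non-zero for some $N$ and $\rho$, because rational homology is
generated by fundamental classes of manifolds.

\section{Concluding remarks}

\begin{enumerate}
\item The classes $\cR(a)$ and $\mu_a$ are not new. The closest earlier work is
\cite{hurder} and \cite{reznikov}. Hurder proves non-triviality results for
$\mu$-classes and applies them to the homotopy groups of $B\Gamma$ and to volume
preserving groups. Reznikov detects the Borel classes on the full volume preserving
group of tori. If $n$ is large compared with the degree, then torus bundles can
replace the group $A$, so that the low degree part of Theorem \ref{loc} is within
reach of these methods. To our knowledge Theorem \ref{main} was not known for any
manifold. For odd $n$ it reaches the degree $\frac{n(n+1)}{2}-1$, which exceeds the
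virtual cohomological dimension of $SL(n,\Z)$.
\item The use of affine simplices and the passage to the Lie algebra are taken from
\cite{bunke}. Invariant forms on $\Met(M)$ were related to the cohomology of
diffeomorphism groups earlier by Brooks and Trauber \cite{brookstrauber}. The
method of detecting classes by rational models of the section space in the
Mather--Thurston theorem was used by Morita \cite{morita} for the circle.
\item The other constructions of bounded classes of volume preserving groups which
we know start from the fundamental group of $M$ or, for surfaces, from braid groups
(see \cite{bm}, and the recent papers \cite{brandenbursky}, \cite{nosaka}). They give
nothing for spheres and balls of dimension $\ge3$. The volume form is essential in
Theorem \ref{bdthm}, since the group of all compactly supported diffeomorphisms of
an open ball has no bounded cohomology in positive degrees \cite{monodnariman}.
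\item Formula (\ref{ca}) involves only first derivatives. So our non-vanishing
results for $H^*(G)$ hold for the corresponding groups of $C^r$-diffeomorphisms,
$r\ge1$. Without a volume form, the analogue of $\oBG$ for compactly supported
$C^1$-diffeomorphisms of $\R^n$ is acyclic \cite{tsuboi}.
\item We have not decided whether $\cR(a)\not=0$ in degrees $>n+1$ if $M$ is open or
has a non-zero rational Pontrjagin class. The first open case is $\cR(b_1)$ for
$\R^3$. The proof of Theorem \ref{loc} works in all degrees if the restriction of
$\tilde F$ to $Z\times\{*\}$ is null-homotopic. Is this the case?
\end{enumerate}

\end{document}
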